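\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddd}{{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
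\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$tt^*$ geometry and Hodge structures for Frobenius manifolds]
{$tt^*$ geometry and mixed Hodge structures for Frobenius manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hertling constructed $tt^*$ geometry on the Frobenius manifolds of hypersurface singularities. Its real structure comes from Lefschetz thimbles, and its positivity from the mixed Hodge structure of the Milnor fiber. We show that no singularity is needed. Suppose that on a generically semisimple Frobenius manifold only two idempotents merge in codimension one. Then every irreducible germ of it carries canonical $tt^*$ geometry, and the metric becomes positive definite along the Euler flow. Polarized mixed Hodge structures, the semicontinuity of the spectrum and unitarity bounds for the charges follow.

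The first part (chapters \ref{s2}--\ref{s4}) proves a Hartogs theorem for the positivity of arbitrary $(TERP)$-structures and uses it for a reduction to rank two. The second part (chapters \ref{s5}--\ref{s6}) derives the Hodge theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

\noindent
Cecotti and Vafa \cite{CV1}\cite{CV2} found $tt^*$ geometry on moduli spaces of unitary $N=2$ field theories. The topological twist of such a theory retains only holomorphic data, which Dubrovin \cite{Du2} axiomatized as Frobenius manifolds. His axioms mention neither a real structure nor an inequality.

Hertling \cite{He2} joined the two geometries in the notion of a CDV-structure and constructed it on the unfolding space of any isolated hypersurface singularity. He conjectured that, far along the Euler flow, the hermitian metric $h$ is positive definite and the eigenvalues of the supersymmetric index $\QQ$ approach the spectrum \cite[Conjecture 1.4]{He2}. The first assertion was proved by Hertling and Sevenheck \cite{HSe}. The second follows from work of Sabbah \cite{Sab2} and Mochizuki \cite{Mo1}. All of this needs two inputs from the function: its Lefschetz thimbles, and the mixed Hodge structure of Steenbrink and Varchenko \cite{St1}\cite{Va1}.

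The purpose of this paper is to recover both inputs from the axioms of a Frobenius manifold, under one condition in codimension one.

Let $(M,\circ,e,E,g)$ be a connected Frobenius manifold of dimension $\mu$ with $\Lie_E(g)=(2-d)g$. Put $C_\xi=-\xi\circ$, $\UU=E\circ$ and $\VV=\nabla^gE-\frac{2-d}{2}\id$. The lift $H$ of $TM$ to $\C\times M$ carries the first structure connection
\begin{equation}\label{1.1}
\nabla=\nabla^g+\frac1zC+\Bigl(\frac1z\UU-\VV\Bigr)\frac{\ddd z}{z},
\end{equation}
and $g$ gives a flat pairing $P$ between the fibers over $(z,t)$ and $(-z,t)$.

\begin{definition}\label{t1.1}
The Frobenius manifold is {\it ordinary} if $\UU$ has generically $\mu$ different eigenvalues, and if the set where it has an eigenvalue of multiplicity $\geq3$ has codimension $\geq2$.
\end{definition}

By \cite[Theorems 2.11 and 4.7]{He1} this means that $M$ is generically semisimple and that, at generic points of the caustic, it is an F-manifold of type $I_2(m)\times A_1^{\mu-2}$. The Frobenius manifolds of singularities and of finite Coxeter groups are ordinary, and so are all their tensor products (section \ref{s6.2}).

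Write $H_t=H|_{\C\times\{t\}}$, and let $H_t^{(\rho)}$ be its pull back by $w\mapsto z=e^{-\rho}w$. The flow of $E+\overline E$ for time $\rho$ transforms $H_t$ into $H_t^{(\rho)}$ \cite[Lemma 7.19]{He2}. The latter is defined for all $\rho\in\R$, even if the flow is not. Once a real structure is given, we call $H_t^{(\rho)}$ {\it positive} if it is pure and its metric $h$ is positive definite (section \ref{s2.1}).

Formally at $z=0$, the bundle $H_t$ splits according to the eigenvalues $u$ of $\UU|_t$. Let $H_{t,u}$ be the summand for $u$, with its exponential factor removed. If it is regular singular, it has a tuple $\Exp(t,u)$ of exponents \cite[7.3]{He2}. In our normalization they are symmetric around $0$.

\begin{theorem}\label{t1.2}
Let $M$ be an ordinary Frobenius manifold with a point at which $\UU$ has only one eigenvalue.

(a) The structure connection has exactly one real structure such that $H_t^{(\rho)}$ is positive for each $t$ and all large $\rho$. It defines a CDV-structure outside of a nowhere dense real analytic set $R\subset M$.

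(b) For each compact set $L\subset M$ there is a $\rho_0$ such that $H_t^{(\rho)}$ is positive for $t\in L$ and $\rho\geq\rho_0$. For $\rho\to\infty$ the eigenvalues of $\QQ$ tend to $\bigcup_u\Exp(t,u)$.

(c) If the backward orbit of $t$ under $E+\overline E$ has a limit point in $M$, then $H_t^{(\rho)}$ is positive for all $\rho\in\R$.
\end{theorem}

So Hertling's construction and his conjecture extend to every ordinary germ whose tangent algebra is local. The next result needs no distinguished point.

\begin{theorem}\label{t1.3}
Let $M$ be an ordinary Frobenius manifold, $t\in M$, and $u$ an eigenvalue of $\UU|_t$.

(a) $H_{t,u}$ is regular singular with rational exponents. It has a real structure for which the filtration $\widetilde F^\bullet$ of \cite[7.3]{He2} gives polarized mixed Hodge structures, of weight $0$ on the part with monodromy eigenvalue $1$ and of weight $-1$ on the remaining part.

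(b) For all $(t',u')$ close to $(t,u)$ and all $a\in\R$, counting with multiplicities,
\[
\sharp\bigl(\Exp(t',u')\cap(a,a+1]\bigr)\leq\sharp\bigl(\Exp(t,u)\cap(a,a+1]\bigr).
\]

(c) If $T_tM$ is a local algebra and $\mu\geq2$, then the two smallest exponents satisfy $\alpha_2-\alpha_1\geq\frac1{\mu+1}$.
\end{theorem}

For quasihomogeneous solutions of the WDVV equations one obtains the properties which in physics come from unitarity.

\begin{corollary}\label{t1.4}
Let $(M,0)$ be an ordinary germ with $E(0)=0$, with $T_0M$ local and with $\mu\geq2$. Then $E=\sum(1-q_i)t_i\partial_{t_i}$ in suitable flat coordinates, and
\[
0=q_1<\tfrac1{\mu+1}\leq q_2\leq\dots\leq q_\mu=d .
\]
On the space $\{t\mid t_i=0\text{ if }q_i>1\}$ of relevant and marginal deformations, the $tt^*$ metric is regular and positive definite at all scales. The zero set of $E$ carries a sum of variations of polarized Hodge structures. If $d<1$, then $(M,0)$ is the Frobenius manifold of a finite Coxeter group.
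\end{corollary}

The source of positivity is the following general result, in which no semisimplicity is assumed. A $(TERP)$-structure is {\it uniformly positive near $t_0$} if there is a $\rho_0$ such that $H_t^{(\rho)}$ is positive for all $\rho\geq\rho_0$ and all $t$ in one neighborhood of $t_0$.

\begin{theorem}\label{t1.5}
Let $H$ be a $(TERP)$-structure over a complex manifold $M$, and let $Z\subset M$ be an analytic set of codimension $\geq2$. If $H$ is uniformly positive near each point of $M-Z$, then it is uniformly positive near each point of $M$.
\end{theorem}

It is proved in chapter \ref{s2} with the maximum principle. Chapter \ref{s3} provides a second plurisubharmonic function, which detects nonreal Stokes constants, and it splits a connection into blocks. In chapter \ref{s4} reality and positivity are reduced to the blocks in codimension one. In the ordinary case these have rank at most two, and a monodromy argument settles them. Chapter \ref{s5} treats the Hodge structures and the exponents. There the semicontinuity comes from a Riccati inequality which the $tt^*$-equations imply. Chapter \ref{s6} completes the proofs. It also shows that theorem \ref{t1.2} is false without the condition in codimension one. The large radius limit of quantum cohomology, where all eigenvalues can collide along a divisor, is not covered.

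\bigskip
For singularities, the Hodge structures in theorem \ref{t1.3} (a) are those of \cite{St1}\cite{Va1}, part (b) is due to Varchenko and Steenbrink \cite{Va2}\cite{St2}, and the inequality $\alpha_1<\alpha_2$ is due to M.~Saito \cite{SM}. Positivity at all scales for tame functions is Sabbah's theorem \cite{Sab2}. None of these results is used here. On abstract Frobenius manifolds, positivity was known at semisimple points: Dubrovin \cite{Du1} proved it for real Stokes matrices and large $\rho$, and Lin \cite{Li} gave a CDV-structure which is diagonal in canonical coordinates. The structure connection at coalescing eigenvalues and along a caustic of type $I_2(m)$ was studied in \cite{CDG} and \cite{Re}.

Several ideas have precedents. Chapter \ref{s2} is modelled on the horizontal pseudoconvexity of period domains \cite{GS}. Section \ref{s3.1} rests on the wall crossing formula of \cite{CV2} and resembles the attractor flows of \cite{KS}. Section \ref{s3.3} is a uniform version of a Riemann--Hilbert argument from \cite{Du1} and \cite{HSe}. That sets of high codimension should not matter is suggested by the theory of microdifferential systems \cite{KV}. The identity \eqref{5.6} is a variant of the Weitzenb\"ock formula for Nahm's equations \cite{Hi}.

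\section{A Hartogs theorem for $tt^*$ geometry}\label{s2}

\noindent
Section \ref{s2.1} fixes notations. In section \ref{s2.2} the norms of flat sections are shown to give a plurisubharmonic function which blows up at the boundary of the positive locus. Theorem \ref{t1.5} is deduced in section \ref{s2.3}.

\subsection{Some notations}\label{s2.1}

We follow \cite[ch.~2]{He2}, always with weight $0$. A {\it $(TEP)$-structure} over a complex manifold $M$ consists of a holomorphic bundle $H$ of rank $\mu$ on $\C\times M$, a flat connection $\nabla$ with a pole of Poincar\'e rank $1$ along $z=0$, and a flat symmetric pairing $P:H_{(z,t)}\times H_{(-z,t)}\to\C$, which is holomorphic and nondegenerate also at $z=0$. On $K=H|_{z=0}$ one has the Higgs field $C_\xi=[z\nabla_\xi]$, the pole part $\UU=[z^2\nabla_{\partial_z}]$ and the metric $g=[P]$. For a ball $U\subset M$ let $\HH(U)$ be the space of manyvalued flat sections on $\C^*\times U$.

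A {\it $(TERP)$-structure} has in addition a flat real form over $\C^*\times M$ on which $P$ is real. Conjugation followed by radial parallel transport is a map $\tau:H_{(z,t)}\to H_{(1/\overline z,t)}$. With it $H_t$ is extended to a bundle $\hat H_t$ on $\P^1$. If $\hat H_t$ is trivial, $H_t$ is {\it pure}. If moreover $h=P(\cdot,\tau\cdot)$ is positive definite on the global sections, $H_t$ is {\it positive}. These are open conditions.

On the unit circle $\tau$ is the conjugation. Hence $H_t$ is positive if and only if there are sections $\eps_1,\dots,\eps_\mu$, holomorphic near the closed unit disc and real on its boundary, with
\begin{equation}\label{2.1}
P(\eps_i(z),\eps_j(-z))=\delta_{ij}.
\end{equation}
They extend by reflection to a $\tau$-invariant frame of $\hat H_t$. We declare it orthonormal in every fiber. Then $|P(a,b)|\leq|a|\,|b|$. On the positive locus $(K,C,h)$ is a harmonic bundle, and with its Chern connection $D$ one has \cite[Theorem 2.19]{He2}
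\begin{equation}\label{2.2}
\nabla=D+\frac1zC+zC^\dagger+\Bigl(\frac1z\UU-\QQ-z\,\UU^\dagger\Bigr)\frac{\ddd z}{z},\qquad\QQ^\dagger=\QQ .
\end{equation}

The pull back of $H$ by $(w,t,\rho)\mapsto(e^{-\rho}w,t)$ is a $(TERP)$-structure over $M\times\C$ with members $H_t^{(\rho)}$. Their positivity depends only on $t$ and $\Re\rho$. The pole part is $X=e^\rho\UU$, and the Higgs field is $e^\rho C-X\ddd\rho$. We write $|\cdot|_\rho$ for the norms and a dot for the derivative along the real $\rho$-axis. For fixed $t$, in a $D$-parallel orthonormal frame, \eqref{2.2} gives
\begin{equation}\label{2.3}
\nabla_{\partial_\rho}=\partial_\rho-\frac1wX-wX^\dagger,\qquad
\nabla_{w\partial_w}=w\partial_w+\frac1wX-\QQ-wX^\dagger .
\end{equation}
These operators commute. Therefore
\begin{equation}\label{2.4}
\dot X=X+[\QQ,X],\qquad\dot\QQ=2[X,X^\dagger].
\end{equation}

For $c\in\C$ let $\mathcal E^c$ be the rank one structure with a frame $v$ such that $P(v,v)=1$ and such that $e^{c/z}v$ is flat and real. It is positive for all $\rho$. Tensoring with it preserves positivity and $\QQ$, and it adds $c$ to $\UU$.

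We will repeatedly use Simpson's estimate.

\begin{theorem}[{\cite{Si}, \cite[Proposition 2.1]{Mo2}}]\label{t2.1}
Let $f\,\ddd x$ be the Higgs field of a harmonic bundle of rank $\mu$ on $\{|x|<\delta\}$. If the eigenvalues of $f$ are bounded by $\Lambda$, then $|f(0)|\leq c_\mu(\Lambda+1/\delta)$. The constant $c_\mu$ depends only on $\mu$.
\end{theorem}

\subsection{A plurisubharmonic exhaustion}\label{s2.2}

Let $H$ be a $(TERP)$-structure over a ball $U$, and let $\Omega\subset U\times\R$ be the open set where $H_t^{(\rho)}$ is positive. Choose a basis $s_1,\dots,s_\mu$ of $\HH(U)$ and define on $\Omega$ the continuous function
\begin{equation}\label{2.5}
\psi(t,\rho)=\max_j\ \max_{0\leq\theta\leq2\pi}\ \log\bigl|s_j(e^{-\rho+i\theta},t)\bigr|_\rho .
\end{equation}

\begin{lemma}\label{t2.2}
(a) For fixed $\rho$ the function $\psi$ is plurisubharmonic in $t$.

(b) Each set $\{(t,\rho)\in\Omega\mid\psi\leq c\}$ is closed in $U\times\R$.
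\end{lemma}

\begin{proof}
(a) We may take $\rho=0$ and restrict to a disc with coordinate $x$ and Higgs field $f\,\ddd x$. Let $s$ be flat, and fix $z$ with $|z|=1$. By \eqref{2.2}, $D_xs=-\overline zfs$ and $D_{\overline x}s=-zf^\dagger s$. Since $D_{\overline x}f=0$,
\begin{equation}\label{2.6}
\partial_x|s|^2=-2\overline z\,h(fs,s),\qquad
\partial_x\partial_{\overline x}|s|^2=2|fs|^2+2|f^\dagger s|^2 .
\end{equation}
Now $|h(fs,s)|\leq|s|\min(|fs|,|f^\dagger s|)$ shows $\partial_x\partial_{\overline x}\log|s|^2\geq0$. A continuous supremum of subharmonic functions is subharmonic.

(b) Let $(t_n,\rho_n)$ be a sequence in this set with limit $(t,\rho)\in U\times\R$. Let $\eps_i^{(n)}$ be frames as in \eqref{2.1}, in the coordinate $w$. On $|w|=1$ their pairings with the $s_j$ are bounded by $e^c$. As $P$ is nondegenerate, their coefficients in a fixed holomorphic frame of $H$ are uniformly bounded on $|w|=1$. By the maximum principle they are uniformly bounded on $|w|\leq1$, and by reflection on $|w|\leq2$. So a subsequence converges on $|w|<2$. The limit is real on the circle and satisfies \eqref{2.1}. Thus $(t,\rho)\in\Omega$.
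\end{proof}

\begin{lemma}\label{t2.3}
Let $B\subset U$ be a nowhere dense analytic set, and fix $\rho$. If $H_t^{(\rho)}$ is positive for all $t\notin B$, then it is positive for all $t\in U$.
\end{lemma}

\begin{proof}
Restrict to a small disc, with coordinate $x$, which meets $B$ only at $x=0$. The eigenvalues of the Higgs field $f\,\ddd x$ are bounded. In the coordinate $y=\log x$ the Higgs field is $xf\,\ddd y$. Theorem \ref{t2.1}, on discs of radius $\frac12|\Re y|$, gives $|xf|\to0$ for $x\to0$. By \eqref{2.6}, $\bigl|\ddd\log|s|\bigr|\leq2|xf|\,|\ddd y|$. Hence $\psi=o(\log\frac1{|x|})$. A subharmonic function with this growth is bounded from above near $0$. Lemma \ref{t2.2} (b) applies.
\end{proof}

\subsection{Sets of codimension two}\label{s2.3}

\begin{lemma}\label{t2.4}
Let $Z$ be an analytic set of codimension $\geq2$ in a ball $U$, and let $t_0\in Z$. There are a neighborhood $U'$ of $t_0$ and a compact set $L\subset U-Z$ such that each point of $U'-Z$ lies on a closed affine disc $\Delta\subset U-Z$ with $\partial\Delta\subset L$.
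\end{lemma}

\begin{proof}
Choose affine coordinates $(x,t')\in\C^2\times\C^{\dim U-2}$ at $t_0$ and a small $r$ such that $Z$ meets $\{|x|\leq r,\ t'=0\}$ only in $t_0$. For small $\delta$ the set $L=\{|x|=r,\ |t'|\leq\delta\}$ misses $Z$. Then $Z$ meets each slice $\{|x|\leq r\}\times\{t'\}$ with $|t'|\leq\delta$ in a compact analytic subset of the open ball, that is, in a finite set. A generic line in the slice through a point outside of $Z$ misses this finite set.
\end{proof}

\begin{proof}[Proof of theorem \ref{t1.5}]
Take $t_0\in Z$, a ball $U$ around it, and $U'$ and $L$ as in lemma \ref{t2.4}. By compactness $L\times[\rho_0,\infty)\subset\Omega$ for some $\rho_0$. Let $\Delta$ be one of the discs. Again by compactness, $\Delta\times\{\rho\}\subset\Omega$ for large $\rho$. Let $\rho_1$ be the smallest number $\geq\rho_0$ with $\Delta\times(\rho_1,\infty)\subset\Omega$.

By lemma \ref{t2.2} (a), $\psi$ is bounded on $\Delta\times(\rho_1,\rho_1+1]$ by its maximum on $L\times[\rho_1,\rho_1+1]$. By lemma \ref{t2.2} (b), $\Delta\times\{\rho_1\}\subset\Omega$. As $\Omega$ is open, $\rho_1=\rho_0$. Thus $(U'-Z)\times[\rho_0,\infty)\subset\Omega$. Lemma \ref{t2.3} adds the points of $Z\cap U'$.
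\end{proof}

\section{Stokes constants and blocks}\label{s3}

\noindent
In this chapter and the next, $H$ is a $(TEP)$-structure over a connected manifold $M$. It is assumed to be {\it generically semisimple}: the analytic set $B$ where $\UU$ has a multiple eigenvalue is not all of $M$. Section \ref{s3.1} treats the Stokes data on $M-B$. Section \ref{s3.2} cuts $H$ into blocks near a point of $B$, and section \ref{s3.3} puts the blocks together again.

\subsection{The shortest bad pair}\label{s3.1}

We recall the classical facts, see \cite[Lecture 3]{Du2} and \cite[ch.~II and III]{Sab1}. For $t\notin B$ let $u_1,\dots,u_\mu$ be the eigenvalues of $\UU$. Let $v_i$ be eigenvectors with $g(v_i,v_j)=\delta_{ij}$; they are unique up to sign. The pair $(t,\theta)\in(M-B)\times\R$ is {\it admissible} if no difference $u_i-u_j$ with $i\neq j$ lies in $e^{i\theta}\R$.

For such a pair there is a unique basis $Y^\theta=(y_1^\theta,\dots,y_\mu^\theta)$ of manyvalued flat sections with
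\begin{equation}\label{3.1}
e^{-u_i/z}y_i^\theta(z)\to v_i\quad\text{for }z\to0,\ |\arg z-\theta|\leq\tfrac\pi2 .
\end{equation}
It is locally constant in $(t,\theta)$, and the convergence is locally uniform. One has
\begin{equation}\label{3.2}
P\bigl(y_i^\theta(z),y_j^{\theta+\pi}(e^{i\pi}z)\bigr)=\delta_{ij}.
\end{equation}
For any $\theta$ the {\it Stokes factor} $S^\theta$ is defined by $Y^{\theta+0}=Y^{\theta-0}S^\theta$. Its diagonal entries are $1$, and for $i\neq j$ its entry $(i,j)$ vanishes unless $u_j-u_i\in e^{i\theta}\R_{>0}$. In that case the entry is the {\it Stokes constant} $s_{ij}(t)$. By \eqref{3.2}, $S^{\theta+\pi}$ is the inverse transpose of $S^\theta$.

For admissible $(t,\theta)$ the {\it Stokes matrix} $S$ is defined by $Y^{\theta+\pi}=Y^\theta S$. It is the ordered product of the Stokes factors between $\theta$ and $\theta+\pi$, and it determines them. It is upper triangular if $\Im(u_ie^{-i\theta})$ increases with $i$.

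Fix a subring $\A\subset\C$. Call a pair $(i,j)$ {\it bad} at $t$ if $s_{ij}(t)\notin\A$, and put
\begin{equation}\label{3.3}
\beta(t)=\max\bigl\{|u_i-u_j|^{-1}\ \big|\ (i,j)\text{ is bad at }t\bigr\},\qquad\max\emptyset=0 .
\end{equation}
The Stokes constants jump when three eigenvalues become collinear, but $\beta$ does not.

\begin{lemma}\label{t3.1}
The function $\beta$ is continuous and plurisubharmonic on $M-B$. Its zero set is open and closed.
\end{lemma}

\begin{proof}
Fix $t$. Write $(k,l)\prec(i,j)$ if, at $t$, the oriented segment from $u_k$ to $u_l$ is a proper subsegment of that from $u_i$ to $u_j$. Let $\theta=\arg(u_j-u_i)(t)$, and let $\delta>0$ be small. For $t'$ near $t$ one has $Y^{\theta\pm\delta}(t')=Y^{\theta\pm\delta}(t)$. So $S^\theta(t)$ is the ordered product of the $S^{\theta'}(t')$ with $|\theta'-\theta|<\delta$.

It follows that $s_{ij}(t)-s_{ij}(t')$ is an integer polynomial in the $s_{kl}(t')$ with $(k,l)\prec(i,j)$. By induction along $\prec$, it is also an integer polynomial in the corresponding $s_{kl}(t)$. Therefore the set $I$ of $\prec$-minimal bad pairs is the same at $t$ and at $t'$.

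For $t'$ close to $t$, the relation $(k,l)\prec(i,j)$ implies $|u_k-u_l|<|u_i-u_j|$ at $t'$. Hence $\beta=\max_{(i,j)\in I}|u_i-u_j|^{-1}$ near $t$, with a fixed set $I$. All claims follow.
\end{proof}

Suppose that all Stokes constants are real. Then the real span of $Y^\theta(t)$ is independent of $\theta$ and locally constant in $t$. It is monodromy invariant, because the monodromy relates $Y^\theta$ and $Y^{\theta+2\pi}$. For a ball $U$ the set $U-B$ is connected, so this span is a well defined real form of $\HH(U)$. By \eqref{3.2} it makes $H$ a $(TERP)$-structure over all of $M$. We call it the {\it canonical real structure}.

\begin{definition}\label{t3.2}
$H$ is {\it unitary} if its Stokes constants are real and if, with the canonical real structure, it is uniformly positive near each point.
\end{definition}

\subsection{Splitting into blocks}\label{s3.2}

Let $c_1,\dots,c_k$ be the different eigenvalues of $\UU$ at a point $t_0$. Near $t_0$ the eigenvalues form $k$ clusters. Choose $\theta$ and the numbering such that $\Im(c_ae^{-i\theta})$ increases strictly with $a$. For small $\eta>0$ put
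\[
\Sigma_+=\{|\arg z-\theta|<\tfrac\pi2+\eta\},\qquad\Sigma_-=e^{i\pi}\Sigma_+ .
\]

\begin{proposition}\label{t3.3}
Over a small ball $U$ around $t_0$ there are $(TEP)$-structures $H^1,\dots,H^k$, and there are flat isomorphisms $\phi_\pm$ from $H'=\bigoplus H^a$ to $H$ over $\Sigma_\pm\times U$, with the following properties.

(a) $\phi_+$ and $\phi_-$ have the same invertible asymptotic expansion at $z=0$, and $P(\phi_+\cdot,\phi_-\cdot)$ is the pairing of $H'$.

(b) The pole part of $H^a$ has the $a$-th cluster as eigenvalues. The Stokes constants of $H^a$ are those $s_{ij}$ of $H$ for which $u_i$ and $u_j$ lie in this cluster. For admissible $(t,\theta')$ with $|\theta'-\theta|<\eta$, the maps $\phi_+$ and $\phi_-$ send the bases $Y^{\theta'}$ and $Y^{\theta'+\pi}$ of $H'$ to those of $H$.

(c) There is a $c>0$ such that, on each component of $\Sigma_+\cap\Sigma_-$, the map $\phi_+^{-1}\phi_--\id$ is a sum of flat maps $H^b\to H^a$ for pairs $(a,b)$ with $\Re\frac{c_a-c_b}{z}\leq-\frac{2c}{|z|}$.
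\end{proposition}

We call the $H^a$ {\it blocks} of $H$ at $t_0$.

\begin{proof}
Take $\eta$ and $U$ so small that no difference of eigenvalues from two different clusters lies in $e^{i\theta'}\R$ for $|\theta'-\theta|\leq3\eta$. For these $\theta'$ the factors $S^{\theta'}$ and $S^{\theta'+\pi}$ are block diagonal. As $U-B$ is connected, the span in $\HH(U)$ of the $y_i^{\theta'}(t)$ in the $a$-th cluster is independent of the admissible pair $(t,\theta')$. The same holds for $\theta'+\pi$. These two decompositions of $\HH(U)$ give flat projectors $\pi_a^\pm$ over $\Sigma_\pm\times U$. By \eqref{3.2}, $P(\pi_a^+\cdot,\pi_b^-\cdot)=0$ for $a\neq b$. Over $\Sigma_+\cap\Sigma_-$ define
\[
\sigma=\sum_a\pi_a^+\pi_a^- .
\]

Consider the component around $\arg z=\theta+\frac\pi2$. For $t\notin B$ choose an admissible $\theta'\in(\theta+\eta,\theta+3\eta)$. The matrix of $\sigma$ in the basis $Y^{\theta'}$ is $S_0S^{-1}$, where $S_0$ is the block diagonal part of the Stokes matrix $S$. So $\sigma-\id$ is strictly block upper triangular. By \eqref{3.1} it is exponentially small for $z\to0$, locally uniformly on $U-B$. The other component is symmetric.

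By the maximum principle on small circles, the values of a holomorphic function near a point of $B$ are bounded by its values on a compact subset of $U-B$. So the estimate for $\sigma-\id$ is locally uniform on $U$.

Glue $H|_{\Sigma_-\times U}$ to $H|_{\Sigma_+\times U}$ by $\sigma$. The result is a flat bundle $H'$ on $\C^*\times U$ with maps $\phi_\pm$ such that $\phi_+\phi_-^{-1}=\sigma$. This gives (c). The orthogonality of the projectors yields $P(\sigma\cdot,\cdot)=P(\cdot,\sigma\cdot)$, so $P(\phi_+\cdot,\phi_-\cdot)$ defines a flat symmetric pairing on $H'$.

Now apply the Malgrange--Sibuya theorem with parameters \cite[II.6]{Sab1}. After shrinking $U$ and $\eta$, it gives near $z=0$ a factorization $\sigma=\gamma_+\gamma_-^{-1}$. Here the $\gamma_\pm$ are automorphisms of $H$ over $\Sigma_\pm\times U$ with a common invertible asymptotic expansion. The maps $\phi_\pm^{-1}\gamma_\pm$ agree on the overlap, and we use them to extend $H'$ across $z=0$. In the resulting frame the matrices of the connection and the pairing are single valued. They have asymptotic expansions with the same pole orders as those of $H$. So $H'$ is a $(TEP)$-structure, and (a) holds.

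The last claim in (b) follows from the uniqueness in \eqref{3.1}. Since $\sigma\pi_a^-=\pi_a^+\sigma$, the projectors glue to flat selfadjoint projectors of $H'$. By \eqref{3.1} they are bounded at $z=0$ for $t\notin B$. So their Laurent series have no negative terms, for any $t$. Let the $H^a$ be their images. The Stokes matrix of $H'$ is $S_0$, and the block diagonal parts of the Stokes factors of $S$ are those of $S_0$. This proves (b).
\end{proof}

\subsection{Gluing of positive blocks}\label{s3.3}

\begin{proposition}\label{t3.4}
Suppose that the Stokes constants of $H$ are real and that the blocks $H^a$ at $t_0$ are unitary. Then $H$ is uniformly positive near $t_0$. At $t_0$, in suitable orthonormal bases, the matrices $X$ and $\QQ$ of $H$ differ from those of $H'$ by $o(1)$ for $\rho\to\infty$.
\end{proposition}

\begin{proof}
Write $H^a=\mathcal E^{c_a}\otimes H_0^a$. Let $\rho_1\geq1$ be such that all $H_0^a$ are positive for $\rho\geq\rho_1-1$ on a compact neighborhood of $t_0$. For $\delta>0$ let $U_\delta$ be a smaller neighborhood, on which the eigenvalues of their pole parts are bounded by $\delta$. Put $n(w)=|w|+|w|^{-1}$. The constants $C$ below are independent of $\delta$, of $t\in U_\delta$ and of $\rho\geq\rho_1$.

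Theorem \ref{t2.1}, on unit discs in the $\rho$-plane, gives $|X|\leq C(1+\delta e^\rho)$ for $H_0^a$. Let $\Phi_a(w,\rho)$ be the matrix of a fixed flat basis of $H_0^a$ in a $D$-parallel real orthonormal frame. Integrate \eqref{2.3}, first in $w$ at $\rho=\rho_1$ and then in $\rho$. For $\arg w$ in a bounded interval this gives
\begin{equation}\label{3.4}
|\Phi_a^{\pm1}|\leq\exp\bigl(C(\rho+\delta e^\rho)\,n(w)\bigr).
\end{equation}
For $H^a$ the matrix $\Phi_a$ is multiplied by $e^{\Theta_a}$, where $\Theta_a=e^\rho(c_a/w+\overline{c_a}w)$.

Let $\eps'$ be the resulting real orthonormal frame of $H'$, and put $\eps_\pm=\phi_\pm\eps'$. By proposition \ref{t3.3} (b) the $\phi_\pm$ respect the canonical real structures, so the frames $\eps_\pm$ are $\tau$-invariant. They extend continuously as frames to $w=0$, and hence to $w=\infty$. They are dual to one another under $P$.

On $\Sigma_+\cap\Sigma_-$ write $\eps_-=\eps_+G$. The nonzero blocks of $G-1$ are $e^{\Theta_a-\Theta_b}\Phi_aN_{ab}\Phi_b^{-1}$ with constant matrices $N_{ab}$. For them, proposition \ref{t3.3} (c) gives $|e^{\Theta_a-\Theta_b}|\leq\exp(-2ce^\rho n(w))$. Fix a sufficiently small $\delta$. Then \eqref{3.4} shows
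\begin{equation}\label{3.5}
|G-1|\leq\exp\bigl(-ce^\rho n(w)\bigr)
\end{equation}
for all large $\rho$, uniformly on $U_\delta$.

For such $\rho$ the Riemann--Hilbert problem $\Gamma_+=G\Gamma_-$, $\Gamma(\infty)=1$, on the line $\ell=ie^{i\theta}\R$ is solved by the Neumann series of
\[
\Gamma(w)=1+\frac1{2\pi i}\int_\ell\frac{(G-1)\Gamma_-(w')}{w'-w}\,\ddd w'
\]
for $\Gamma_--1$ in $L^2(\ell)$. The solution is bounded, because $\ell$ can be rotated within $\Sigma_+\cap\Sigma_-$. By \eqref{3.5} it has an expansion $\Gamma_0+\Gamma_1w+\dots$ at $0$, in which $\Gamma_0-1$ and $\Gamma_1$ are $O(\exp(-ce^\rho))$.

The sections $\eps_\pm\Gamma_\pm$ glue to global sections on $\P^1$. Their Gram matrix for $h$ is the constant $\Gamma_+(w)^{tr}\,\overline{\Gamma_-(-1/\overline w)}=\Gamma_0^{tr}$. It is positive definite for large $\rho$, uniformly on $U_\delta$. So these sections form a frame, and $H$ is uniformly positive near $t_0$.

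Finally, the connection has the same matrix in the frames $\eps_\pm$ as in $\eps'$. Its first two coefficients at $w=0$ are $X$ and $-\QQ$. Passing to $\eps_\pm\Gamma_\pm$ conjugates them by $\Gamma_0$ and adds a commutator of $X$ with $\Gamma_0^{-1}\Gamma_1$ to the second. For $H'$ one has $X=O(e^\rho)$, and $\QQ=O(e^{2\rho})$ by \eqref{2.4}. So this change and a subsequent orthonormalization cause errors $o(1)$.
\end{proof}

\section{Reduction to codimension one}\label{s4}

\noindent
Section \ref{s4.1} gives a criterion for unitarity, for blocks of any rank. Section \ref{s4.2} shows that blocks of rank two satisfy it automatically.

\subsection{A criterion}\label{s4.1}

\begin{theorem}\label{t4.1}
Let $Z\subset M$ be an analytic set of codimension $\geq2$. Suppose that $H$ has unitary blocks at each point of $M-Z$, and let $\A\subset\R$ be the ring generated by their Stokes constants. Suppose that $\UU$ has only one eigenvalue at some point $t_0\in M$. Then all Stokes constants of $H$ lie in $\A$, and $H$ is unitary.
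\end{theorem}

\begin{proof}
Consider the function $\beta$ for this ring. Near a point of $M-Z$, a bad pair must join two different clusters, by proposition \ref{t3.3} (b). So $\beta$ is bounded near that point.

We claim that $\beta$ is bounded near $t_0$ also if $t_0\in Z$. Use lemma \ref{t2.4}. A disc $\Delta$ through a point $t\notin B\cup Z$ meets $B$ in a finite set. On $\Delta-B$ the function $\beta$ is bounded and subharmonic. The maximum principle holds for such functions, so $\beta(t)\leq\sup_{L-B}\beta<\infty$. By continuity this bound holds on $U'-B$.

All differences $u_i-u_j$ tend to $0$ for $t\to t_0$. As $\beta$ is bounded, there are no bad pairs near $t_0$. By lemma \ref{t3.1} there are none on the connected set $M-B$. In particular $H$ has a canonical real structure. By proposition \ref{t3.4} it is uniformly positive near each point of $M-Z$. Theorem \ref{t1.5} finishes the proof.
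\end{proof}

\subsection{Blocks of rank two}\label{s4.2}

We need one global solution of the $tt^*$-equations. In rank two the following theorem goes back to the study of Painlev\'e III in \cite{MTW}.

\begin{theorem}[{\cite[Theorem 5.9]{HSa}}]\label{t4.2}
Let $t\notin B$. If the Stokes matrix $S$ of $H_t$ is real and $S+S^{tr}$ is positive definite, then $H_t$ with its canonical real structure is positive.
\end{theorem}

\begin{lemma}\label{t4.3}
Let $H$ have rank two over a ball $U$. Suppose that $(u_1-u_2)^2$ is a unit times $x^m$, where $x$ is one of the coordinates and $m\geq1$. Then the Stokes constants are $\pm2\cos\frac{\pi k}m$ for some $k$ with $0<k<m$, and $H$ is unitary.
\end{lemma}

\begin{proof}
For $\theta=\arg(u_2-u_1)-\frac\pi2$ the pair $(t,\theta)$ is admissible. Its Stokes matrix is $S=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and $s^2$ is constant on $U-B$. With $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, the inverse transpose of $S$ is $JSJ^{-1}$. Therefore
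\[
Y^{\theta+m\pi}J^m=Y^\theta(SJ)^m .
\]
Let $t$ go once around $B$. Then $\theta$ increases by $m\pi$, while the basis $Y^\theta(t)$ of $\HH(U)$ stays constant. So $Y^{\theta+m\pi}$ equals $Y^\theta$, up to signs and, for odd $m$, up to the order. Hence $(SJ)^m$ is diagonal with entries $\pm1$. Its determinant is $1$, so $(SJ)^m=\pm1$.

The matrix $SJ=\left(\begin{smallmatrix}-s&1\\-1&0\end{smallmatrix}\right)$ is not scalar. So its eigenvalues are $e^{\pm i\pi k/m}$ with $0<k<m$. Thus $s$ is real with $|s|<2$, and $S+S^{tr}$ is positive definite. Rescaling does not change $S$. By theorem \ref{t4.2}, $H_t^{(\rho)}$ is positive for all $\rho$ and all $t\notin B$. By lemma \ref{t2.3} the same holds for $t\in B$.
\end{proof}

Definition \ref{t1.1} makes sense for any $(TEP)$-structure. Blocks of an ordinary structure are ordinary.

\begin{theorem}\label{t4.4}
An ordinary $(TEP)$-structure whose pole part has only one eigenvalue at some point is unitary. In particular, all blocks of any ordinary $(TEP)$-structure are unitary.
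\end{theorem}

\begin{proof}
Let $Z$ be the union of the singular locus of the reduced hypersurface $B$ and of the set where some eigenvalue has multiplicity $\geq3$. At a point of $M-Z$ each block has rank one or is as in lemma \ref{t4.3}. A block of rank one restricts at each point to some $\mathcal E^c$, so it is unitary. Theorem \ref{t4.1} applies.
\end{proof}

\begin{remark}\label{t4.5}
The ring $\A$ is here contained in the ring generated by the numbers $2\cos\frac\pi m$ from lemma \ref{t4.3}. If only $m=2$ and $m=3$ occur, the bases $Y^\theta$ span a flat lattice in the canonical real structure.
\end{remark}

\section{Mixed Hodge structures and exponents}\label{s5}

\noindent
In \cite[ch.~7]{He2} positivity is deduced from a mixed Hodge structure. Section \ref{s5.1} goes the opposite way. The results of sections \ref{s5.2} and \ref{s5.3} depend on the uniformity of the positivity.

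\subsection{Nilpotent pole part}\label{s5.1}

Let $H$ be a regular singular $(TERP)$-structure over a point, with monodromy eigenvalues on the unit circle. Let $V^\bullet$ be the Kashiwara--Malgrange filtration. For $a\in K$ let $\ord(a)$ be the supremum of all $\alpha$ such that $a$ is the value at $0$ of a section in $V^\alpha$. The exponents $\alpha_1\leq\dots\leq\alpha_\mu$ are the jumps of this filtration on $K$. They satisfy $\alpha_i=-\alpha_{\mu+1-i}$ \cite[7.3]{He2}. We use the following correspondence.

\begin{theorem}[{\cite[Theorem 7.20]{He2}, \cite[Theorem 6.6]{HSe}}]\label{t5.1}
Such an $H$ is positive for all large $\rho$ if and only if its filtration $\widetilde F^\bullet$ gives polarized mixed Hodge structures as in theorem \ref{t1.3} (a). In that case the eigenvalues of $\QQ$ tend to the exponents for $\rho\to\infty$.
\end{theorem}

\begin{proposition}\label{t5.2}
Let $H$ be a $(TERP)$-structure over a point, with nilpotent $\UU$, which is positive for all large $\rho$.

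(a) $|X|\to0$ for $\rho\to\infty$. $H$ is regular singular, and the eigenvalues of its monodromy lie on the unit circle. So theorem \ref{t5.1} applies.

(b) For $a\in K-\{0\}$ one has $\log|a|_\rho=-\ord(a)\,\rho+o(\rho)$.
\end{proposition}

\begin{proof}
(a) Theorem \ref{t2.1}, on discs of radius $\rho/2$ in the $\rho$-plane, gives $|X|=O(1/\rho)$. By \eqref{2.4}, $\QQ$ is bounded. By \eqref{2.3} the monodromy along $|w|=1$ and its inverse have norm at most $e^{4\pi|X|}$, which tends to $1$. So the eigenvalues have absolute value $1$. Also by \eqref{2.3}, each flat section $s$ has norm $e^{o(\rho)}$ on $|w|=1$, uniformly for bounded $\arg w$.

Write a holomorphic section of $H$ in the orthonormal frame as $\sigma=\sum_{k\geq0}\sigma_kw^k$. It is annihilated by $\nabla_{\partial_\rho}+\nabla_{w\partial_w}$, so
\[
\dot\sigma=-w\partial_w\sigma+\QQ\sigma+2wX^\dagger\sigma .
\]
Its mean square norm $F=\sum|\sigma_k|^2$ on $|w|=1$ therefore satisfies $\dot F\leq(2|\QQ|+4|X|)F$. Hence the functions $P(\sigma(z),s(-z))$ have moderate growth at $z=0$, first in the square mean on circles and then pointwise. So $H$ is regular singular.

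(b) Let $\alpha=\ord(a)$ and $a=\sigma(0)$ with $\sigma\in V^\alpha$. The coefficients of $\sigma$ in a flat basis are $O(|z|^\alpha|\log z|^\mu)$. So $|a|_\rho\leq F^{1/2}\leq e^{-\alpha\rho+o(\rho)}$.

One has $g(b,b')=0$ if $\ord(b)+\ord(b')>0$. By the symmetry of the exponents, $\{\ord>\alpha\}$ is then the whole orthogonal complement of $\{\ord\geq-\alpha\}$. So $g(a,b)=1$ for some $b$ with $\ord(b)\geq-\alpha$. Now $1\leq|a|_\rho|b|_\rho$ and the upper bound for $b$ give the lower bound for $a$.
\end{proof}

Let $H$ be an ordinary $(TEP)$-structure. By proposition \ref{t3.3} (a), the formal summand $H_{t,c_a}$ is the completion of the restriction to $t$ of $\mathcal E^{-c_a}\otimes H^a$. By theorem \ref{t4.4}, proposition \ref{t5.2} applies to this restriction. So all tuples $\Exp(t,u)$ are defined.

If moreover $H$ is unitary, then proposition \ref{t3.4} and theorem \ref{t5.1} give at each point $t$, in suitable orthonormal bases,
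\begin{equation}\label{5.1}
X=e^\rho\diag(u_i)+o(1),\qquad\QQ=\diag(\alpha_i)+o(1)\qquad(\rho\to\infty).
\end{equation}
Here $(u_i,\alpha_i)$ runs through the pairs with $\alpha_i\in\Exp(t,u_i)$.

\subsection{The gap}\label{s5.2}

\begin{theorem}\label{t5.3}
Let $H$ be a $(TERP)$-structure of rank $\mu$ which is uniformly positive near $t_0$, with $\UU|_{t_0}$ nilpotent. Let $\xi\in T_{t_0}M$ be such that $C_\xi$ is nilpotent. Then for all $a\in K_{t_0}$
\begin{equation}\label{5.2}
\ord(C_\xi a)\geq\ord(a)+\frac1{\mu+1}.
\end{equation}
\end{theorem}

\begin{proof}
Restrict to a disc with coordinate $x$ and with $\partial_x=\xi$ at $x=0$. The eigenvalues of $C_{\partial_x}$ are $O(|x|^{1/\mu})$. For all large $\rho$ one has, on one fixed disc, a harmonic bundle with Higgs field $e^\rho C$. Theorem \ref{t2.1} on $\{|x|<\delta\}$ gives
\[
|C_\xi|_\rho\leq\text{const}\cdot\bigl(\delta^{1/\mu}+e^{-\rho}\delta^{-1}\bigr).
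\]
For $\delta=e^{-\rho\mu/(\mu+1)}$ this is $O(e^{-\rho/(\mu+1)})$. Now use proposition \ref{t5.2} (b).
\end{proof}

\subsection{Semicontinuity}\label{s5.3}

\begin{lemma}\label{t5.4}
Let $(X,\QQ)$ solve \eqref{2.4} on an interval, with $\QQ$ hermitian. For each $b\in\R$ the number of positive eigenvalues of
\begin{equation}\label{5.5}
T_b=\begin{pmatrix}\QQ-b-1&2X^\dagger\\2X&b-\QQ\end{pmatrix}
\end{equation}
is a nondecreasing function of $\rho$.
\end{lemma}

\begin{proof}
The lower left block of $T_b^2$ is $-2(X+[\QQ,X])=-2\dot X$. With $W=2(XX^\dagger+X^\dagger X)$ one finds
\begin{equation}\label{5.6}
\dot T_b+T_b^2=\begin{pmatrix}(\QQ-b-1)^2+W&0\\0&(\QQ-b)^2+W\end{pmatrix}\geq0 .
\end{equation}
The family $T_b$ is hermitian and real analytic. So its eigenvalues $\lambda$ and unit eigenvectors $v$ can be chosen real analytic in $\rho$. Then $\dot\lambda=\langle\dot T_bv,v\rangle\geq-\lambda^2$. Hence a positive eigenvalue stays positive.
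\end{proof}

\begin{theorem}\label{t5.5}
The inequalities in theorem \ref{t1.3} (b) hold for every ordinary $(TEP)$-structure.
\end{theorem}

\begin{proof}
Denote the central pair by $(t_0,u_0)$. Exponents are formal invariants. So we may replace $H$ by its block for $u_0$ and twist it. Then $H$ is ordinary and unitary, $\UU|_{t_0}$ is nilpotent, and $u_0=0$. After shrinking $M$, the structure $H_t^{(\rho)}$ is positive for all $t$ and all $\rho\geq\rho_0$.

Consider the set of pairs $(t,u)$ for which $u$ is an eigenvalue of a given multiplicity. By proposition \ref{t3.3} the monodromy of $H_{t,u}$ is locally constant on it. This set is a difference of analytic sets, so it has finitely many components near $(t_0,0)$. Hence all nearby exponents lie in a discrete set $\Xi\subset\R$ with $\Xi+1=\Xi$. Let $b$ range over the midpoints between neighboring elements of $\Xi$. These have distance $\geq\delta$ from $\Xi$, for some $\delta\in(0,\frac12]$. Each interval $(a,a+1]$ contains the same points of $\Xi$ as some interval $(b,b+1)$. So it suffices to compare the numbers
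\[
N_b(t,u)=\sharp\bigl(\Exp(t,u)\cap(b,b+1)\bigr).
\]

The pair $(X-e^\rho u,\QQ)$ at $t$ also solves \eqref{2.4}. Let $T_b(t,u,\rho)$ be its matrix \eqref{5.5}. By \eqref{5.1} the eigenvalues are
\[
-\tfrac12\pm\sqrt{(\alpha_i-b-\tfrac12)^2+4e^{2\rho}|u_i-u|^2}+o(1),
\]
with an error bound independent of $b$. For large $\rho$ the displayed main terms have absolute value $\geq\delta$. The one with the plus sign is negative exactly if $u_i=u$ and $b<\alpha_i<b+1$. So for large $\rho$ there are $\mu-N_b(t,u)$ positive eigenvalues.

Fix $\rho_1\geq\rho_0$ such that the error at $(t_0,0,\rho_1)$ is less than $\delta/2$. For $(t,u)$ in a neighborhood of $(t_0,0)$ which is independent of $b$, the matrices $T_b(t,u,\rho_1)$ and $T_b(t_0,0,\rho_1)$ differ by less than $\delta/2$ in a continuous orthonormal frame. Then $T_b(t,u,\rho_1)$ has $\mu-N_b(t_0,0)$ positive eigenvalues. Lemma \ref{t5.4} on $[\rho_1,\infty)$ gives $N_b(t,u)\leq N_b(t_0,0)$.
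\end{proof}

\section{The case of Frobenius manifolds}\label{s6}

\noindent
Now $H$ is the $(TEP)$-structure \eqref{1.1}. Section \ref{s6.1} proves the remaining statements of the introduction. Section \ref{s6.2} gives two classes of examples and a counterexample.

\subsection{Proofs of the main results}\label{s6.1}

\begin{proof}[Proof of theorem \ref{t1.2}]
By theorem \ref{t4.4}, $H$ is unitary. Together with \eqref{5.1} this gives (b) and the existence of the real structure in (a).

For the uniqueness take $t\notin B$. By \cite[ch.~8]{Mo1}, a $(TERP)$-structure with $\mu$ different eigenvalues which is positive for all large $\rho$ is mixed in the sense of \cite{HSe}. That is, the lines $\C y_i^\theta$ are real and the formal summands of rank one are positive. This forces the $y_i^\theta$ to be real.

The connection \eqref{1.1} has a logarithmic pole at $z=\infty$, and $\VV e=\frac d2e$. So $e^{\pi id}$ is an eigenvalue of the monodromy. Proposition \ref{t5.2} (a), applied at the given point after a twist, shows $d\in\R$. Let $R$ be the real analytic set where $H_t$ is not pure. For each $t$, the set of those $\rho$ for which $H_t^{(\rho)}$ is not pure is real analytic and bounded from above, hence discrete. Therefore $R$ has no interior points. By \cite[Theorem 5.15]{He2}, a real structure on \eqref{1.1} with $d\in\R$ defines a CDV-structure wherever it is pure. This proves (a).

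(c) Let $t_s$ be the point which is reached from $t$ at time $-s$. Then $H_t^{(\rho)}\cong H_{t_s}^{(\rho+s)}$. There are arbitrarily large $s$ for which $t_s$ lies in a fixed compact set. Apply (b).
\end{proof}

\begin{proof}[Proof of theorem \ref{t1.3}]
(a) Regularity and the Hodge structures were obtained in section \ref{s5.1}. For the rationality choose $\nu\in\Q$ such that $\VV+\nu$ has no integer eigenvalue. The second structure connection \cite[ch.~9]{He1} is a flat connection on the complement of the divisor $\{\det(\UU-\lambda)=0\}$ in $\C\times M$. In the direction of $\lambda$ it is
\[
\partial_\lambda+(\VV+\nu)(\UU-\lambda)^{-1}.
\]
As $\VV$ is skew symmetric, the residue at a simple eigenvalue has rank one and trace $-\nu$. So the local monodromy is quasiunipotent at generic points of the divisor. By Kashiwara's theorem \cite{Ka} it is then quasiunipotent along every disc which meets the divisor only in its center, in particular around $u$ in $\C\times\{t\}$.

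On this line the connection is the inverse Fourier--Laplace transform of $H_t$, twisted by a rational power of $z$. By the stationary phase formula \cite[ch.~V]{Sab1}, the monodromy of $H_{t,u}$ is, up to that twist, the monodromy on the vanishing cycles at $u$. So it is quasiunipotent, and the exponents are rational.

(b) is theorem \ref{t5.5}.

(c) Here $\UU|_t$ has only one eigenvalue, so $H$ is unitary, and theorem \ref{t5.3} applies after a twist. Every $\xi$ in the maximal ideal satisfies $\ord(\xi)=\ord(C_\xi e)\geq\ord(e)+\frac1{\mu+1}$. This ideal has codimension one.
\end{proof}

\begin{proof}[Proof of corollary \ref{t1.4}]
By theorem \ref{t1.2} (c), $H_0$ is positive. As $\UU|_0=0$, its pole is logarithmic. The residue is $-\VV$ by \eqref{1.1} and $-\QQ$ by \eqref{2.2}. So $\VV$ is semisimple with real eigenvalues. This gives the form of $E$, where the $q_i$ are the eigenvalues of $\frac d2-\VV$.

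Because of $\Lie_E(\circ)=\circ$, the endomorphism $\frac d2-\VV$ is a derivation of $T_0M$. So it kills $e$ and preserves the maximal ideal. An eigenvector with eigenvalue $q$ has order $q-\frac d2$. Now \eqref{5.2} and the symmetry of the exponents give the inequalities.

If $t_i=0$ for all $i$ with $q_i>1$, then the backward orbit of $t$ converges, and theorem \ref{t1.2} (c) applies. On the zero set of $E$ the structure is positive with $\UU=0$. By \cite[Theorem 3.1]{He2} it is a sum of two variations of polarized Hodge structures. If $d<1$, then all degrees $1-q_i$ are positive. By \cite[Theorem 5.25]{He1} a generically semisimple germ with positive degrees comes from a finite Coxeter group.
\end{proof}

\subsection{Examples}\label{s6.2}

(A) {\it Singularities.} At a generic point of the bifurcation set of a semiuniversal unfolding, the function has one $A_2$-point or two $A_1$-points with the same value. So every Frobenius structure on this F-manifold is ordinary. For the structures in \cite[8.1]{He2}, stationary phase identifies $Y^\theta$ with the basis dual to the Lefschetz thimbles, up to a common constant and a power of $z$. In this case the arguments above give a new proof of the existence of the polarized mixed Hodge structure and of the semicontinuity of the spectrum. It uses no resolution of the singularity and no compactification of the Milnor fiber.

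\medskip
(B) {\it Tensor products.} Kaufmann \cite{Kau} constructed the tensor product $M'\otimes M''$ of two germs of Frobenius manifolds. It comes with a map of germs $M'\times M''\to M'\otimes M''$ along which the eigenvalues of $\UU$ are $u_i'+u_j''$. We claim that $M'\otimes M''$ is ordinary if both factors are.

It suffices to exclude triple eigenvalues along a divisor in $M'\times M''$. Outside of the two bifurcation sets, the $u_i'$ and $u_j''$ are coordinates, and a triple eigenvalue imposes two independent linear conditions. At a generic point of a divisor $B'\times M''$, equal eigenvalues have the same index $j$, so at most two of them coincide. The same holds for $M'\times B''$. This proves the claim.

Thus theorem \ref{t1.2} and corollary \ref{t1.4} apply to all tensor products of Frobenius manifolds of irreducible Coxeter groups, including the noncrystallographic ones. For instance, $H_3\otimes I_2(5)$ has the charges $0,\frac25,\frac35,\frac45,1,\frac75$. Its marginal line carries a variation of polarized Hodge structures.

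\medskip
(C) {\it The condition in codimension one is needed.} On $\C^4$ let $g$ be the antidiagonal metric, and let $\VV=\diag(\frac34,\frac14,-\frac14,-\frac34)$. Let $A=(a_{ij})$ be $g$-symmetric, with $a_{i+1,i}=1$ and with $a_{ij}=0$ for $i>j+1$. These matrices form an affine space of dimension $6$. For a coordinate $x$ on $\C$ put
\[
C_{\partial_x}=-\bigl(a_{ij}x^{j-i+1}\bigr),\qquad\UU=-\tfrac x2\,C_{\partial_x}.
\]
Then $\partial_x\UU-[C_{\partial_x},\VV]+C_{\partial_x}=0$, so this is a Frobenius type structure \cite[5.2]{He2}. The first basis vector is an eigenvector of $\VV$, and it is cyclic for $C_{\partial_x}$ at $x=0$. By \cite[Theorem 4.5]{HM} the structure is induced from a germ of a Frobenius manifold with $E(0)=0$ and tangent algebra $\C[p]/(p^4)$. This germ is generically semisimple if $A$ has four different eigenvalues, which is true for generic $A$.

Suppose that its Stokes matrices were real for all $A$ in a nonempty open set. Being holomorphic in $A$, they would be locally constant. Fixing the eigenvalues of $A$, we would get a family of dimension $\geq2$ of matrices $A$ whose $(TEP)$-structures at $x=1$ are isomorphic.

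On the other hand, $A$ is determined by this $(TEP)$-structure together with its logarithmic extension to $z=\infty$. The monodromy has two eigenspaces of dimension two, for the eigenvalues $\pm i$. The extension is given by a line in each of them, and $P$ determines the second line from the first \cite[7.5]{He2}. So such a family has dimension at most $1$, a contradiction.

Hence there are $A$ with nonreal Stokes matrices. By the uniqueness argument in section \ref{s6.1}, no real structure on their structure connections has the property in theorem \ref{t1.2} (a).

\end{document}
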